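# Uniqueness of BSL and the units of algebraic K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an algebraic Adams–Priddy theorem: after localization at any prime, the space $BSL(R)^+$ has only one infinite loop structure that is functorial in the commutative ring $R$. We then determine the spectrum of units $gl_1K(R)$, integrally and for every commutative ring, in terms of additive K-theory. For a field $F$, it follows that $gl_1K(F)$ splits off its 1-truncation if and only if $2$ is a square in $F$. This corrects a theorem of Carmeli and Luecke. We also answer their question about the strict unit $[\Sigma^2\mathbb Z]$.

## 1. Introduction

### 1.1. Previous results

Adams and Priddy [AP] proved that $BSU$ has a unique infinite loop structure at each prime. Tensor product and direct sum therefore define the same $p$-local spectrum, so $gl_1KU$ agrees $p$-locally with additive K-theory above low degrees. On the level of groups, such isomorphisms are due to Atiyah–Segal [AS] and tom Dieck [tD]. Rezk [Re] computed an explicit logarithm of spectra in the $K(1)$-local setting.

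For algebraic K-theory, the best previous result I know is due to Carmeli and Luecke [CL]. They prove that $\tau_{\ge2}gl_1K(R)\simeq\tau_{\ge2}K(R)$ after $p$-completion when $R$ is $\mathbb Z$ or $\mathbb F_\ell$. For finite fields see also [Ma, VIII].

Their method compares $K(R)$ with its $K(1)$-localization. For a general ring, that comparison applies only above a bound depending on the étale cohomological dimension, and it gives nothing in characteristic $p$. In another direction, Riou [Ri] described the operations on the K-theory space and on the additive motivic spectrum, but did not compare different deloopings.

### 1.2. New results

Rings are commutative, $K(R)$ is connective K-theory, and "natural" refers to functors of ∞-categories. Let $\mathrm{Pic}(R)$ and $\mathrm{pic}(R)$ be the spectra of invertible modules and of $\mathbb Z$-graded invertible modules. Put
$$SK(R)=\mathrm{fib}\big(\det\colon K(R)\to \mathrm{pic}(R)\big).$$
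Its homotopy groups are $SK_0(R),SK_1(R),K_2(R),K_3(R),\dots$. The base component of $\Omega^\infty SK(R)$ is $BSL(R)^+$.

**Theorem A.** *Let $E$ be any functor from rings to connective spectra, with a natural equivalence of pointed spaces $\Omega^\infty E(R)\simeq\Omega^\infty SK(R)$. For every prime $p$ there is a natural equivalence of spectra*
$$E(R)_{(p)}\simeq SK(R)_{(p)}.$$
*Likewise, if $\Omega^\infty E(R)\simeq BSL(R)^+$ naturally, then $E(R)_{(p)}\simeq\tau_{\ge1}SK(R)_{(p)}$ naturally.*

The functor $SK$ is the Zariski sheafification of $\tau_{\ge2}K$ in connective spectra. Let $SK_\otimes$ be the sheafification of $\tau_{\ge2}gl_1K$. Translation by $1$ identifies their underlying spaces, so Theorem A applies to $SK_\otimes$. In this case we obtain an explicit and integral answer.

Write $\psi^px=x^p+p\,\theta x$ in the λ-ring $K_0(R)$. Let $SK_{\mathbb Q}=\bigoplus_{i\ge2}K^{(i)}$ be the decomposition by Adams weight (see §5). For $i\ge2$ set
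$$e_i=(1-p^{i-1})_p\in\prod_p\mathbb Z_p^\times=\widehat{\mathbb Z}^\times .$$

**Theorem B.** *Let $R$ be any ring.*

1. *For every prime $p$ there is a natural equivalence $\ell_p\colon SK_\otimes(R)_{(p)}\to SK(R)_{(p)}$. It sends $x\in1+SK_0(R)$ to*
$$\frac1p\log\frac{x^p}{\psi^px}:=\sum_{k\ge1}(-1)^k\,\frac{p^{k-1}}k\Big(\frac{\theta x}{x^p}\Big)^k. \tag{1}$$
*In particular, $\tau_{\ge2}gl_1K(R)_{(p)}\simeq\tau_{\ge2}K(R)_{(p)}$.*

2. *There is a natural equivalence*
$$SK_\otimes(R)\simeq\mathrm{fib}\Big(\bigoplus_{i\ge2}K^{(i)}(R)\longrightarrow SK(R)\otimes\mathbb Q/\mathbb Z\Big),$$
*where the map on the $i$-th summand is $e_i$ times the canonical map.*

Replacing each $e_i$ by $1$ gives $SK(R)$. Thus the multiplicative spectrum is the additive one, reglued by the Euler factors of $\zeta(1-i)$. There is no hypothesis on regularity, dimension or characteristic. For example, if $R$ is any $\mathbb F_p$-algebra, then $\tau_{\ge2}gl_1K(R)_{(p)}$ is a product of Eilenberg–MacLane spectra, because $K(R)_{(p)}$ is a module over $K(\mathbb F_p)_{(p)}=H\mathbb Z_{(p)}$. The equivalences in Theorem B(1) extend to all quasi-compact quasi-separated schemes by Zariski descent.

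It remains to attach the line bundles and the sign. Let
$$\partial\colon HK_1(R)\to\tau_{\ge2}K(R)$$
be the Postnikov boundary map. For $a\in K_1(R)$, let $\delta_a\colon H\mathbb Z/2\to\Sigma HK_1(R)$ be its class in $\mathrm{Ext}(\mathbb Z/2,K_1(R))=K_1(R)/2$.

At the prime 2, the localization sequence and $\ell_2$ identify $\tau_{\ge2}K(\mathbb Z[1/2])$ with $SK_\otimes(\mathbb Z)$. The unit $2\in\mathbb Z[1/2]^\times$ therefore defines a map
$$\kappa=\Sigma\partial\circ\delta_2\colon H\mathbb Z/2\longrightarrow\Sigma SK_\otimes(\mathbb Z).$$

**Theorem C.** *For every ring $R$ there is a natural fibre sequence*
$$gl_1K(R)\longrightarrow H\big(C(\operatorname{Spec}R,\mathbb Z/2)\big)\longrightarrow\Sigma\mathrm{Pic}(R)\oplus\Sigma SK_\otimes(R).$$
*Here $C$ denotes locally constant functions. The second map is the unique natural map that equals $(Sq^2,\kappa)$ for $R=\mathbb Z$.*

Theorems B and C together determine $gl_1K(R)$. Following [CL], say that a connective spectrum or sheaf $X$ *splits at 1* if $X\simeq\tau_{\le1}X\oplus\tau_{\ge2}X$.

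**Theorem D.**

1. *The Zariski sheaf $gl_1K$ splits at 1 after inverting 2 in its homotopy groups. Its restriction to $\mathbb Z[\sqrt2]$-algebras splits at 1 integrally.*
2. *For a field $F$, the spectrum $gl_1K(F)$ splits at 1 if and only if 2 is a square in $F$.*
3. *Neither $gl_1K(\mathbb Z)$ nor the sheaf $gl_1K$ splits at 1.*
4. *The strict unit $[\Sigma^2\mathbb Z]\in[H\mathbb Z,gl_1K(\mathbb Z)]$ has infinite order.*

Part (4) answers the question left open in [CL, §5.3].

**A correction.** Parts (2) and (3) contradict, at the prime 2, the splitting theorems stated in [CL] for $\mathbb Z$, for all $\mathbb F_\ell$, and for the sheaf. The gap is in [CL, §4.2]. A group $A$ is known there to be $\mathbb Z/2$, $\mathbb Z/4$ or $(\mathbb Z/2)^2$. The proof that $A=(\mathbb Z/2)^2$ then uses $|A|=4$ without excluding the first case. Proposition 6.1 below gives a short proof of non-splitting that is independent of the rest of this paper.

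### 1.3. The method

The Bousfield–Kuhn functor produces maps from any delooping $E$ to $K(1)$-local K-theory. We lift them to K-theory itself in the universal case. The functor $E$ is built from powers of its underlying space, and those are built from Grassmannians. The obstructions therefore involve only $K(\mathbb Z[1/p])$ and $K(\mathbb F_p)$.

The first obstruction vanishes by the Lichtenbaum–Quillen theorem for the single ring $\mathbb Z[1/p]$. The second is a symmetric 2-cocycle on $BSU$, and it vanishes because $H_*(BSU)$ is a polynomial ring. The use of Grassmannians follows Riou, and the filtration in §3 is in the spirit of the Breen–Deligne resolution.

## 2. Preliminaries

A spectrum is *$d$-truncated* if its homotopy vanishes above degree $d$. We write $M^\wedge_p$ for completion, $KU_p$ for $KU^\wedge_p$, and $M_\Lambda$ for localization with respect to a subring $\Lambda\subset\mathbb Q$.

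### 2.1. Quoted theorems

**(AP)** If $M$ is a connective spectrum with $\Omega^\infty M\simeq BSU$, then $M_{(p)}\simeq\tau_{\ge4}KU_{(p)}$ [AP].

**(BK)** There is a functor $\Phi$ from pointed spaces to spectra with $\Phi\Omega^\infty\simeq L_{K(1)}$ (Bousfield, Kuhn; see [Ku]).

**(H)** The Pontryagin ring $H_*(BSU;\mathbb Z)$ for direct sum is polynomial on generators of even degree [Ad, Ko].

**(Op)** One has $[ku,KU_p]=[KU,KU_p]=\mathbb Z_p[[\mathbb Z_p^\times]]$, and a measure acts on $\pi_{2i}$ by its $i$-th moment. Such an operation is determined by its underlying map of spaces; see [MST].

**(LQ)** The map $K(R)^\wedge_p\to L_{K(1)}K(R)$ is a connective cover when $R=\mathbb Z[1/p]$. This is a case of the Lichtenbaum–Quillen theorem; see [W, VI], and [CL, §2.2] for this precise form. The same holds when $R$ is an algebraically closed field of characteristic different from $p$ [Su].

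**(Q)** For $n>0$, the group $K_n(\mathbb F_p)$ is finite of order prime to $p$, and it vanishes for $n$ even. For odd $q$, the spectrum $K(\mathbb F_q)^\wedge_2$ is the connective cover of the fibre of $\psi^q-1$ on $KU_2$ [Q; Ma, VIII].

**(R)** There is a map of spectra $gl_1KU_p\to KU_p$ whose effect on the degree-zero cohomology of finite complexes is given by (1) [Re, Theorem 1.9].

### 2.2. Reduction to smooth schemes

Put $B=\Omega^\infty SK$. A *delooping* is a functor $E$ from rings to connective spectra together with a natural pointed equivalence $\Omega^\infty E\simeq B$. Since $B$ is a Zariski sheaf, $E$ is a Zariski sheaf of connective spectra. It therefore extends to schemes.

**Lemma 2.1.** *Every delooping is left Kan extended from smooth $\mathbb Z$-algebras.*

*Proof.* The category of smooth algebras mapping to a given ring has finite coproducts, so it is sifted. On connective spectra, $\Omega^\infty$ is conservative and preserves sifted colimits. Hence being left Kan extended depends only on the underlying functor to spaces.

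The property holds for $K$ by a theorem of Bhatt and Lurie. It holds for $\mathrm{pic}$, whose underlying stack $\mathbb Z\times B\mathbb G_m$ is smooth with affine diagonal. For both statements see [EHKSY, Appendix A, in particular Proposition A.0.4]. So it holds for the fibre $SK$, hence for $B$, hence for $E$. ∎

Localizations and fibre sequences of spectra commute with left Kan extension. It thus suffices to construct the equivalences in Theorems A and B on the category $\mathrm{Sm}$ of smooth separated $\mathbb Z$-schemes of finite type. Through §5, presheaves are on $\mathrm{Sm}$.

On this category, $K$ is an $\mathbb A^1$-invariant Nisnevich sheaf of spectra. Also $\mathrm{pic}$ is a Zariski sheaf of spectra, since $H^{>0}_{\rm Zar}(X,\mathbb Z)$ and $H^{>1}_{\rm Zar}(X,\mathbb G_m)$ vanish for regular $X$.

For a presheaf of spectra $T$ and a presheaf of spaces $Y$, write
$$T(Y)=\mathrm{map}(\Sigma^\infty_+Y,T),\qquad T^0(Y)=\pi_0T(Y).$$
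A tilde denotes the reduced theory. A map $E\to T$ from a delooping has an *underlying class* in $\widetilde T^0(B)$.

### 2.3. Grassmannians and complex points

Let $U\subset\Omega^\infty K$ be the rank zero part. The map
$$B\times B\mathbb G_m\to U,\qquad (y,\mathcal L)\mapsto y+[\mathcal L]-1,$$
is an equivalence of pointed presheaves. Let $r\colon U\to B$ be the resulting retraction.

Let $\mathrm{Gr}_N$ be the Grassmannian of $N$-planes in $2N$-space, and let $u\in\widetilde K^0(\mathrm{Gr}_N)$ be the tautological bundle minus $N$. By Morel–Voevodsky [MV, §4, Theorem 3.13], these classes define a motivic equivalence $\operatorname{colim}_N\mathrm{Gr}_N\to U$.

The functor $X\mapsto X(\mathbb C)$ extends to a colimit-preserving functor $Y\mapsto|Y|$ from presheaves to spaces. It preserves finite products and inverts motivic equivalences. Hence $|U|=BU$ and $|B|=BSU$.

Because it preserves products, it takes a presheaf of connective spectra $E$ to a connective spectrum $|E|$ with $\Omega^\infty|E|=|\Omega^\infty E|$. For any spectrum $M$,
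$$[\,|E|,M\,]=[E,M^{\rm an}],\qquad\text{where } M^{\rm an}(X)=\mathrm{map}(\Sigma^\infty_+X(\mathbb C),M).$$
Passing to topological vector bundles gives a map of presheaves of $E_\infty$-rings $c\colon K\to KU^{\rm an}$. It identifies $|K|$ with $ku$.

Call a presheaf of $K$-modules $T$ a *Künneth sheaf* if it is an $\mathbb A^1$-invariant Nisnevich sheaf and the product maps
$$K_0(\mathrm{Gr}_N^m)\otimes\pi_*T(\mathbb Z)\to\pi_*T(\mathrm{Gr}_N^m)$$
are isomorphisms for all $N$ and $m$. Grassmannians are cellular, so $K_0(\mathrm{Gr}_N^m)$ is free of finite rank, and the presheaves
$$K,\qquad K'\colon X\mapsto K(X[1/p]),\qquad KU^{\rm an}$$
are Künneth sheaves. The class is closed under products, under fibres and cofibres of $K$-linear maps, and under objectwise Bousfield localization.

The restriction maps $K_0(\mathrm{Gr}_{N+1}^m)\to K_0(\mathrm{Gr}_N^m)$ are onto [Ri, §1]. So for a Künneth sheaf the Milnor sequence gives
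$$\pi_jT(U^m)=\lim_N\ K_0(\mathrm{Gr}_N^m)\otimes\pi_jT(\mathbb Z). \tag{2}$$
Since $B$ is a retract of $U$, we obtain:

**Lemma 2.2.** *Let $T\to T'$ be a $K$-linear map of Künneth sheaves, and let $Y$ be $U^m$ or $B^m$. If $\pi_jT(\mathbb Z)=0$, then $\pi_jT(Y)=0$. If $\pi_jT(\mathbb Z)\to\pi_jT'(\mathbb Z)$ is injective, or bijective, then so is $\pi_jT(Y)\to\pi_jT'(Y)$.* ∎

In particular $c$ gives isomorphisms
$$K_\Lambda^0(B^m)\cong KU^0_\Lambda(BSU^m),\qquad (K^\wedge_p)^0(B^m)\cong KU_p^0(BSU^m), \tag{3}$$
which we use as identifications. The *degrees* $a_i\in\Lambda$ of a class in $\widetilde K^0_\Lambda(B)$ are its restrictions to the Bott generators $S^{2i}\to BSU$, for $i\ge2$. A class on $U$ similarly has degrees $a_i$ for $i\ge1$.

## 3. Three lemmas on deloopings

Fix a delooping $E$, and write $+$ for the addition it defines on $B$. Put $E_0=\Sigma^\infty B$. The difference between the sum of the two projections and the addition map $\Sigma^\infty B^2\to\Sigma^\infty B$ factors through the split quotient $E_0^{\otimes2}$. Call the resulting map $h\colon E_0^{\otimes2}\to E_0$, and let $W$ be its cofibre.

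**Lemma 3.1.** *The counit $E_0\to E$ extends to a map $W\to E$ with the following property. If $T(B^m)$ is $d$-truncated for all $m$, then $\mathrm{map}(E,T)$ is $d$-truncated and $\mathrm{map}(E/W,T)$ is $(d-2)$-truncated.*

*Proof.* Let $\mathcal C_n$ be the class of presheaves generated under colimits and extensions by the objects $\Sigma^nE_0^{\otimes m}$ with $m\ge1$. The class $\mathcal C_0$ is closed under tensor products. For $M\in\mathcal C_n$, the spectrum $\mathrm{map}(M,T)$ is $(d-n)$-truncated. So it suffices to show that $E\in\mathcal C_0$ and $E/W\in\mathcal C_2$.

Working objectwise, put $B_k=\Omega^\infty\Sigma^kE$ and $E_k=\Sigma^{-k}\Sigma^\infty B_k$. Then $E=\operatorname{colim}E_k$. The space $B_{k+1}$ is the bar construction on $B_k$, and its skeletal filtration has quotients $\Sigma^jB_k^{\wedge j}$ for $j\ge1$. Hence $E_{k+1}$ has an exhaustive filtration that starts with $E_k$ and has further quotients
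$$\Sigma^{(j-1)(k+1)}E_k^{\otimes j},\qquad j\ge2.$$
By induction every $E_k$ lies in $\mathcal C_0$, and so does $E$.

All the displayed quotients lie in $\mathcal C_2$, except possibly the one with $(k,j)=(0,2)$. That one is attached by the alternating sum of the face maps, which is $h$ up to sign. So $W$ is the second stage of the filtration of $E_1$, and $E/W\in\mathcal C_2$. ∎

**Lemma 3.2.** *Let $T$ be a Zariski sheaf of spectra.*

1. *If $T$ is objectwise $d$-truncated, then $\mathrm{map}(E,T)$ is $(d-2)$-truncated.*
2. *If $T$ is rational, then the underlying class map $[E,T]\to\widetilde T^0(B)$ has a left inverse $\rho$ that is natural in $T$.*

*Proof.* The presheaves $\pi_0E$ and $\pi_1E$ vanish Zariski locally. So neither $\mathrm{map}(E,T)$ nor $T(\Omega^\infty E)$ changes if we replace $E$ by the objectwise cover $\tau_{\ge2}E$. This proves (1).

For a connected spectrum $M$, the diagonals and the counit give a natural map
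$$(\Sigma^\infty\Omega^\infty M)_{\mathbb Q}\longrightarrow\prod_{n\ge1}\big(M_{\mathbb Q}^{\otimes n}\big)^{h\Sigma_n}.$$
It is an equivalence by the Milnor–Moore theorem. The factor $n=1$ provides a natural section of the rationalized counit. Apply this to $M=\tau_{\ge2}E$, and define $\rho$ by restriction along the section. ∎

The next lemma shows that topology detects equivalences.

**Lemma 3.3.** *Let $\Lambda\subset\mathbb Q$, and let $\lambda\colon E\to SK_\Lambda$ be a map. Suppose its underlying class $f\in\widetilde K^0_\Lambda(B)$ has all its degrees $a_2,a_3,\dots$ in $\Lambda^\times$. Then $E_\Lambda\to SK_\Lambda$ is an equivalence.*

*Proof.* Both sides are Zariski sheaves of connective spectra, and each is the sheafification of its objectwise connected cover. So it suffices to treat $\pi_n$ for $n\ge1$.

Extend $f$ to the class $g=f\circ r+(\det-1)\in\widetilde K^0_\Lambda(U)$. Its degrees are $a_1=1,a_2,a_3,\dots$. For $X\in\mathrm{Sm}$ it induces an endomorphism $g_*$ of $K_n(X)\otimes\Lambda$. The restriction of $g_*$ to $\pi_nSK(X)\otimes\Lambda$ is the map induced by $\lambda$. We claim that each $x\in K_n(X)$ satisfies
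$$\prod_{i=1}^N(g_*-a_i)\,x=0\quad\text{for some }N. \tag{4}$$
This polynomial has invertible constant term. So (4) implies that $g_*$ is bijective on every invariant $\Lambda$-submodule, which proves the lemma.

The pointed motivic space $S^n\wedge X_+$ is compact. Hence $x=\chi^*u$ for some $N$ and some pointed motivic map $\chi\colon S^n\wedge X_+\to\mathrm{Gr}_N$. Put $I=\widetilde K^0(\mathrm{Gr}_N)$ and $Q=I/I^2$. Products of reduced classes vanish on a suspension, so $\chi^*\colon I\to K_n(X)$ factors through $Q$.

For $i\le N$, the generator of $\pi_{2i}BU$ lifts to $\mathrm{Gr}_N(\mathbb C)$. Restriction to these spheres gives a homomorphism $\iota\colon Q\to\mathbb Z^N$. It is rationally onto, as one sees from the classes $\mathrm{ch}_i(u)$. The group $Q$ is generated by the $N$ elements $\gamma^1u,\dots,\gamma^Nu$. Therefore $\iota$ is injective.

Regard $v\in I$ as a pointed map $\mathrm{Gr}_N\to U$. Then $\iota(g\circ v)=D\,\iota(v)$, where $D=\mathrm{diag}(a_1,\dots,a_N)$. So $D$ preserves the submodule $Q\otimes\Lambda\subset\Lambda^N$, and it takes the class of $v$ to that of $g\circ v$. It follows that
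$$\chi^*(Dv)=\chi^*(g\circ v)=g_*(\chi^*v).$$
Since $\prod_i(D-a_i)=0$, equation (4) follows. ∎

## 4. Lifting maps from topology

Fix a prime $p$ and a delooping $E$. Let $L=L_{K(1)}K'$, formed objectwise. The schemes $X$ and $X[1/p]$ have the same complex points, and $KU_p^{\rm an}$ is objectwise $K(1)$-local. So $c$ factors as
$$K^\wedge_p\longrightarrow (K')^\wedge_p\longrightarrow L\longrightarrow KU_p^{\rm an}. \tag{5}$$
We show that each of these maps is surjective on $[E,-]$, starting from the right.

**Lemma 4.1.** *The map $[E,L]\to[E,KU_p^{\rm an}]$ is onto.*

*Proof.* Spectra that are bounded above are $K(1)$-acyclic. So (BK) gives equivalences of presheaves
$$L_{K(1)}E\simeq\Phi B\simeq L_{K(1)}SK\simeq L_{K(1)}K.$$
Both targets in the statement are objectwise $K(1)$-local, so we may replace $E$ by $K$. It now suffices to lift each $\alpha\in[K,KU_p^{\rm an}]=[KU,KU_p]$ to a map $K\to K^\wedge_p$. We argue as in [Ri, §5].

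The motivic spectrum $KGL$ is the colimit of the spectra $\Sigma_{\mathbb P^1}^{-n}\Sigma^\infty_{\mathbb P^1}\Omega^\infty K$ along multiplication by the Bott element. The Milnor sequence gives a surjection
$$[KGL,KGL^\wedge_p]\longrightarrow\lim_n\ \widetilde{(K^\wedge_p)}{}^0(\Omega^\infty K).$$
The sheaf $\Omega^\infty K$ is a disjoint union of copies of $U$, and $c$ preserves products and Bott elements. By Lemma 2.2, $c$ therefore identifies this tower with the corresponding tower of groups $\widetilde{KU}{}_p^0(\mathbb Z\times BU)$.

The operation $\alpha$ defines an element of the limit. Lift it to a map $KGL\to KGL^\wedge_p$, and pass to underlying presheaves of spectra to get $\tilde\alpha\colon K\to K^\wedge_p$. Then $c\tilde\alpha$ and $\alpha$ have the same underlying map of spaces. They agree by (Op). ∎

**Lemma 4.2.** *The map $[E,(K')^\wedge_p]\to[E,L]$ is onto.*

*Proof.* The cofibre $T$ of $(K')^\wedge_p\to L$ is a Künneth sheaf, and $T(\mathbb Z)$ is $(-1)$-truncated by (LQ). Lemmas 2.2 and 3.1 give $[E,T]=0$. ∎

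**Lemma 4.3.** *The map $[E,K^\wedge_p]\to[E,(K')^\wedge_p]$ is onto.*

*Proof.* Let $T$ be the fibre of $K^\wedge_p\to(K')^\wedge_p$. We prove that $[E,\Sigma T]=0$.

The presheaf $T$ is a Künneth sheaf. By the localization sequence and (Q),
$$T(\mathbb Z)=K(\mathbb F_p)^\wedge_p=H\mathbb Z_p.$$
Multiplication by a generator gives a $K$-linear map $K^\wedge_p\to T$. By Lemma 2.2 and (3), each $T(B^m)$ is concentrated in degree 0, and
$$T^0(B^m)\cong KU_p^0(|B|^m).$$
These isomorphisms are compatible with all maps between powers of $B$.

*Step 1: symmetric cocycles are coboundaries.* Suppose $z\in T^0(B^2)$ satisfies
$$z(x,0)=0,\qquad z(x,y)=z(y,x),\qquad z(x,y)+z(x+y,w)=z(y,w)+z(x,y+w).$$
We claim that $z(x,y)=t(x)+t(y)-t(x+y)$ for some $t\in\widetilde T^0(B)$.

Let $P=KU_0(|B|)\otimes\mathbb Z_{(p)}$, with augmentation $\epsilon$ and with the Pontryagin product defined by $|E|$. By (AP), this ring is isomorphic to the Pontryagin ring for direct sum. By (H) and the collapsing Atiyah–Hirzebruch spectral sequence, it is a polynomial ring over $\mathbb Z_{(p)}$. Moreover $T^0(B^m)=\mathrm{Hom}(P^{\otimes m},\mathbb Z_p)$.

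The three conditions on $z$ say that the product
$$(a,m)(b,n)=\big(ab,\ \epsilon(a)n+\epsilon(b)m-z(a\otimes b)\big)$$
makes $P\oplus\mathbb Z_p$ a commutative $\mathbb Z_{(p)}$-algebra with unit $(1,0)$. Since $P$ is polynomial, the projection to $P$ has an algebra section $a\mapsto(a,t(a))$. This $t$ proves the claim.

*Step 2: the obstruction vanishes.* Let $\xi\colon E\to\Sigma T$ be a map, with fibre $q\colon E'\to E$. Since $\pi_{-1}T(B)=0$, the counit lifts to a map $s\colon E_0\to E'$. Equivalently, $s$ is a pointed section of $\Omega^\infty E'\to B$.

It follows that $\pi_nE'(Y)\to\pi_nE(Y)$ is onto for every presheaf $Y$ and every $n\ge0$, and likewise for reduced groups. In particular the sequences
$$0\to T^0(B^m)\to (E')^0(B^m)\to E^0(B^m)\to0$$
are exact.

The element $z=s(x)+s(y)-s(x+y)$ thus lies in $T^0(B^2)$ and satisfies the conditions of Step 1. After replacing $s$ by $s-t$ we have $z=0$, that is, $sh=0$. So $s$ extends to a map $s'\colon W\to E'$.

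The composite $qs'$ agrees on $E_0$ with the map $W\to E$ of Lemma 3.1. Their difference therefore comes from a map $\Sigma E_0^{\otimes2}\to E$. This is an element of $\pi_1\widetilde E(B\wedge B)$, so it lifts to $E'$. Correcting $s'$ by a lift, we find that $W\to E$ itself lifts to $E'$.

Hence $\xi$ vanishes on $W$ and factors through $E/W$. By Lemma 3.1, $\mathrm{map}(E/W,T)$ is $(-2)$-truncated. So $\xi=0$. ∎

**Theorem 4.4.** *Let $\phi\colon|E|\to KU_p$ be a map of spectra whose underlying class $f$ lies in the subgroup $\widetilde{KU}{}^0_{(p)}(BSU)=\widetilde K^0_{(p)}(B)$. Then there is a map of presheaves of spectra $\lambda\colon E\to SK_{(p)}$ with underlying class $f$.*

*Proof.* By Lemmas 4.1–4.3, $\phi$ lifts along (5) to a map $\lambda_p\colon E\to K^\wedge_p$. By (3), its underlying class is the image of $f$.

Let $\lambda_0=\rho(f)\colon E\to K_{\mathbb Q}$, with $\rho$ as in Lemma 3.2. By that lemma, the images of $\lambda_0$ and $\lambda_p$ in $[E,(K^\wedge_p)_{\mathbb Q}]$ both equal $\rho$ of the image of $f$. The arithmetic fracture square then gives a map $\lambda\colon E\to K_{(p)}$ lifting $\lambda_p$. Its underlying class is $f$, by the injectivity statement in Lemma 2.2.

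Finally, $[E,\mathrm{pic}_{(p)}]=0$ by Lemma 3.2(1). So $\lambda$ lifts to $SK_{(p)}$. ∎

**Proof of Theorem A.** We have $\Omega^\infty|E|=BSU$. By (AP) there is an equivalence $|E|_{(p)}\simeq\tau_{\ge4}KU_{(p)}$. Let $\phi\colon|E|\to KU_p$ be the resulting map. Its underlying class is $p$-local, and its degrees are units.

Theorem 4.4 and Lemma 3.3 give $E_{(p)}\simeq SK_{(p)}$ on $\mathrm{Sm}$. Lemma 2.1 extends this equivalence to all rings.

If instead $\Omega^\infty E=BSL^+$, then the Zariski sheafification of $E$ is a delooping, and $E$ is its objectwise connected cover. So the second statement follows from the first. ∎

## 5. The logarithm and the integral formula

In this section $E=SK_\otimes$. Let $x\in K^0(B)$ be $1$ plus the tautological class.

**Proof of Theorem B(1).** The map $c$ and Rezk's logarithm give a map
$$\phi\colon|E|\to gl_1KU_p\to KU_p.$$
By (R), its underlying class pulls back along $\mathrm{Gr}_N\to U\xrightarrow{r}B$ to the series (1). There the series is a finite sum, because $\theta x$ has rank zero and is nilpotent. Its coefficients $p^{k-1}/k$ lie in $\mathbb Z_{(p)}$. By (2), the hypothesis of Theorem 4.4 holds, and we obtain $\ell_p\colon E\to SK_{(p)}$.

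On $S^{2i}$, formula (1) sends $1+y$ to $(1-p^{i-1})y$. These degrees are $p$-local units for $i\ge2$. By Lemmas 3.3 and 2.1, $\ell_p$ is a $p$-local equivalence on all rings.

Every element of $SK_0(R)$ is pulled back from the class $r(u)$ on some Grassmannian. So formula (1) holds for every ring. ∎

Riou [Ri, §5] decomposes $KGL_{\mathbb Q}$ into Adams eigenspectra. This gives a decomposition $K_{\mathbb Q}=\bigoplus_iK^{(i)}$ on $\mathrm{Sm}$, with $\psi^k$ acting by $k^i$ on $\pi_*K^{(i)}$. The weights $i\le1$ account exactly for the rank, the Picard group and the units [So]. Hence $SK_{\mathbb Q}=\bigoplus_{i\ge2}K^{(i)}$. For arbitrary rings we define $K^{(i)}$ by left Kan extension, and the decomposition persists by Lemma 2.1.

**Proof of Theorem B(2).** We first construct a rational logarithm. The class $\log x\in\widetilde K^0_{\mathbb Q}(B)$ is primitive for the multiplication on $\Omega^\infty|E|$. A primitive rational cohomology class of a connected infinite loop space is stable. So $\log x$ underlies a map $\phi_0\colon|E|\to KU_{\mathbb Q}$.

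Put $\ell_0=\rho(\log x)\colon E\to K_{\mathbb Q}$. Naturality of $\rho$ gives $c\ell_0=\phi_0$. By (3), the underlying class of $\ell_0$ is $\log x$, and all its degrees are 1. By Lemmas 3.2(1) and 3.3, $\ell_0$ lifts to an equivalence $E_{\mathbb Q}\simeq SK_{\mathbb Q}$.

Write $\widehat M=\prod_pM^\wedge_p$. The maps $\ell_p$ combine to a map $\hat\ell\colon E\to\widehat{SK}$. By part (1), it induces an equivalence
$$E\otimes\mathbb Q/\mathbb Z\simeq\widehat{SK}\otimes\mathbb Q/\mathbb Z=SK\otimes\mathbb Q/\mathbb Z.$$
Let $e\colon SK_{\mathbb Q}\to\widehat{SK}_{\mathbb Q}$ be $e_i$ times the canonical map on $K^{(i)}$. We claim that
$$\hat\ell=e\circ\ell_0\quad\text{in }[E,\widehat{SK}_{\mathbb Q}]. \tag{6}$$

The sheaf $\widehat{\mathrm{pic}}_{\mathbb Q}$ is 2-truncated. So Lemma 3.2 and (2) give injections
$$[E,\widehat{SK}_{\mathbb Q}]\hookrightarrow[E,\widehat K_{\mathbb Q}]\hookrightarrow\widehat K^0_{\mathbb Q}(B)\hookrightarrow\prod_{N,p}K_0(\mathrm{Gr}_N)\otimes\mathbb Q_p.$$
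In the factor $(N,p)$, the left side of (6) is $(1-\psi^p/p)\log x$. The operator $1-\psi^p/p$ is multiplication by $1-p^{i-1}$ in weight $i$. This proves (6).

Consequently $\ell_0$ and $\hat\ell$ identify the canonical map $E_{\mathbb Q}\to E\otimes\mathbb Q/\mathbb Z$ with the map in the theorem. Its fibre is $E$. Left Kan extension gives the statement for all rings. ∎

**Remark 5.1.** Localization cannot be omitted from Theorem A. A natural equivalence $SK_\otimes\simeq SK$ would give a map $|E|\to KU_3$ with all degrees $\pm1$. This map and Rezk's logarithm are both $K(1)$-equivalences, so they would differ by a measure $\mu\in\mathbb Z_3[[\mathbb Z_3^\times]]$ with moments
$$\int t^i\,d\mu=\pm(1-3^{i-1}),\qquad i\ge2.$$
As $k\to\infty$, the moments with $i=2+2\cdot3^k$ converge to the second moment. This gives $\pm1=\pm2$, which is false.

## 6. The sign and the square root of 2

Write $G=gl_1K$.

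### 6.1. A direct obstruction to splitting

**Proposition 6.1.** *Let $R$ be $\mathbb Z$, or $\mathbb F_q$ for a prime $q\equiv\pm3\pmod 8$. Then $G(R)$ does not split at 1.*

*Proof.* We work 2-locally. Put $bo=\tau_{\ge1}ko$.

*Step 1: the Hurewicz image of $\pi_4bo$ in the spectrum homology group $H_4(bo)$ is divisible by 4.* By Stong [St], $H^*(bo;\mathbb F_2)=\Sigma\,\mathcal A/\mathcal A\,Sq^2$, where $\mathcal A$ is the Steenrod algebra. Through degree 4 it has the basis
$$b,\qquad Sq^1b,\qquad y=Sq^2Sq^1b,$$
in degrees 1, 2 and 4. So $H_3(bo)=0$, and $H_4(bo)$ is cyclic. The latter has rank one, so it is $\mathbb Z_{(2)}$, and $y$ is nonzero on a generator.

The class $b$ comes from $\tau_{\le2}bo$, which has the same cohomology as $bo$ through degree 3. In the cohomology of this truncation we therefore have $Sq^2b=0$, and hence
$$Sq^1y=Sq^3Sq^1b=Sq^2Sq^2b=0.$$
So $y$ lifts to $H^4(\tau_{\le2}bo;\mathbb Z/4)$. The lift defines a surjection $H_4(bo)\to\mathbb Z/4$ that kills the Hurewicz image. This proves Step 1.

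*Step 2: the image of the Hopf map $\nu$ in $K_3(\mathbb F_q)_{(2)}=\mathbb Z/8$ is not divisible by 4.* By (Q), this group is the cokernel of $\psi^q-1$ on $\pi_4KU_2$. The complex $e$-invariant of $\nu$ is $\pm1/12$. That is, the K-theory of the cone of $\nu\colon S^3\to S^0$ has a basis $v_0,v_4$ with
$$(\psi^q-1)v_0=\pm\tfrac{q^2-1}{12}\,v_4.$$
So the image of $\nu$ is $(q^2-1)/12$, up to a unit. For $q\equiv\pm3\pmod8$ this number has 2-adic valuation 1.

*Step 3.* Suppose $G(R)$ splits at 1, and take $q=3$ if $R=\mathbb Z$. There is then a retraction $G(R)\to\tau_{\ge2}G(R)$. The $J$-homomorphism is a map of spectra $\Sigma^{-1}bo\to gl_1\mathbb S$ [Ma], and it is onto on $\pi_3$. Since $K_2(\mathbb F_q)=0$, we can form the composite
$$\Sigma^{-1}bo\to gl_1\mathbb S\to G(R)\to\tau_{\ge2}G(R)\to\tau_{\ge2}G(\mathbb F_q)\to\Sigma^3H\mathbb Z/8.$$
It sends a generator of $\pi_3$ to the image of $\nu$. The effect on $\pi_3$ of a map to $\Sigma^3H\mathbb Z/8$ factors through the Hurewicz map. So Step 1 contradicts Step 2. ∎

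### 6.2. The extension class

For a $\mathbb Z[1/2]$-algebra $R$, put $M(R)=(\tau_{\ge2}K(R))^\wedge_2$. We will use that maps out of a spectrum $Y$ with $Y[1/2]=0$ are unchanged when the target is 2-completed.

**Lemma 6.2.** *Let $R$ be $\mathbb Z[1/2]$ or an algebraically closed field of characteristic different from 2. Let $Y$ be connective and bounded above. Then $\partial$ induces a bijection*
$$[Y,(HK_1(R))^\wedge_2]\to[Y,M(R)].$$

*Proof.* Put $V=L_{K(1)}K(R)$, at the prime 2. The cofibre of the completed map $\partial$ is $(\tau_{\ge1}K(R))^\wedge_2$, which equals $\tau_{\ge1}V$ by (LQ). Since $Y$ is $K(1)$-acyclic, $\mathrm{map}(Y,V)=0$. Thus
$$\mathrm{map}(Y,\tau_{\ge1}V)=\Sigma^{-1}\mathrm{map}(Y,\tau_{\le0}V)$$
is $(-1)$-truncated. The lemma follows from the long exact sequence. ∎

**Proof of Theorem C.** Classes of rank zero in $K_0(R)$ are nilpotent. So a class is a unit exactly when its rank is everywhere $\pm1$. A class of rank 1 is uniquely of the form $[\mathcal L](1+y)$, with $\mathcal L$ invertible and $y\in SK_0(R)$. Also $K_1(R)=R^\times\oplus SK_1(R)$. The rank therefore gives a natural fibre sequence of spectra
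$$\mathrm{Pic}(R)\oplus SK_\otimes(R)\to G(R)\to H\big(C(\operatorname{Spec}R,\mathbb Z/2)\big).$$

The last term is the sheafification of the constant functor $H\mathbb Z/2$ for the topology of finite disjoint unions. The first term is a sheaf of spectra for that topology, since it preserves finite products of rings. So natural maps from the last term to the suspension of the first are determined by, and correspond to, their values at $\mathbb Z$. We compute the two components of the connecting map there.

Consider the map $\mathrm{pic}(\mathbb Z)\to G(\mathbb Z)$ that takes an invertible complex to its class. It is onto on $\pi_0$ and bijective on $\pi_1$. The Koszul sign shows that $\eta$ acts nontrivially on $\pi_0\mathrm{pic}(\mathbb Z)$, hence on $\pi_0G(\mathbb Z)$. So the first component is the nonzero map
$$Sq^2\colon H\mathbb Z/2\to\Sigma\mathrm{Pic}(\mathbb Z)=\Sigma^2H\mathbb Z/2,$$
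as observed in [CL, §2.3].

Call the second component $\kappa'$. With $\overline G=G(\mathbb Z)/\mathrm{Pic}(\mathbb Z)$, it is the connecting map of
$$SK_\otimes(\mathbb Z)\to\overline G\to H\mathbb Z/2. \tag{7}$$
The map $H\mathbb Z=\mathrm{pic}(\mathbb Z)/\mathrm{Pic}(\mathbb Z)\to\overline G$ lifts reduction modulo 2. Passing to fibres over $H\mathbb Z/2$ gives a map
$$\sigma\colon H\mathbb Z\to SK_\otimes(\mathbb Z),\qquad\text{with }\ \kappa'=\Sigma\sigma\circ\beta.$$
Here $\beta$ is the integral Bockstein.

Use $\ell_2$, the localization sequence and (Q) to identify $SK_\otimes(\mathbb Z)^\wedge_2$ with $M(\mathbb Z[1/2])$. By Lemma 6.2, the completion of $\sigma$ is $\partial(w)$ for a unique element
$$w\in K_1(\mathbb Z[1/2])\otimes\mathbb Z_2=\{\pm1\}\times2^{\mathbb Z_2}.$$
Hence $\kappa'=\Sigma\partial\circ\delta_a$, where $a\in\{1,-1,2,-2\}$ represents $w$ modulo squares.

Suppose $a$ is a square modulo an odd prime $q$. Then $\delta_a$ vanishes over $\mathbb F_q$. By naturality of $\ell_2$, so does $\kappa'$, and $G(\mathbb F_q)$ splits at 1. Proposition 6.1 therefore shows that $a$ is a square neither modulo 3 nor modulo 5. But $1$ and $-2$ are squares modulo 3, and $-1$ is a square modulo 5. So $a=2$ and $\kappa'=\kappa$. ∎

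### 6.3. Proof of Theorem D

**(1)** By Theorem C, the sheaf $SK_\otimes$ splits off $G$ whenever $\kappa$ vanishes. It vanishes after inverting 2, because its source does.

Now let $O=\mathbb Z[\sqrt2]$. This ring is Euclidean, so $SK(O)=\tau_{\ge2}K(O)$. Its only prime over 2 has residue field $\mathbb F_2$. The localization sequence and (Q) give $SK(O)^\wedge_2=M(O[1/2])$.

The element 2 is a square in $K_1(O[1/2])$, so $\delta_2$ vanishes there. Hence $\kappa$ vanishes over $O$. As in the proof of Theorem C, the connecting map on the category of $O$-algebras is determined by its value at $O$. This gives the splitting.

**(2)** For a field $F$ we have $SK_\otimes(F)=\tau_{\ge2}G(F)$. If 2 is a square in $F$, which includes characteristic 2, then $F$ is an $O$-algebra and (1) applies.

Conversely, suppose $F$ has characteristic different from 2 and $G(F)$ splits at 1. Then the connecting map $\tau_{\le1}G(F)\to H\mathbb Z/2\to\Sigma SK_\otimes(F)$ is null. Put $Y=\tau_{\le1}G(\mathbb Z)$, and consider the maps
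$$Y\to H\mathbb Z/2\xrightarrow{\ \delta_2\ }\Sigma HK_1(R)\xrightarrow{\ \Sigma\partial\ }\Sigma M(R).$$
They are defined over $\mathbb Z[1/2]$, hence functorially for all $\mathbb Z[1/2]$-algebras $R$.

Let $\mathcal N(R)$ and $\mathcal N'(R)$ be the sets of homotopy classes of nullhomotopies of $Y\to\Sigma HK_1(R)$ and of $Y\to\Sigma M(R)$, respectively. There is a natural map $\mathcal N(R)\to\mathcal N'(R)$. Our assumption implies that $\mathcal N'(F)$ is nonempty.

The fibre of $Y\to H\mathbb Z/2$ is $\Sigma H\mathbb Z/2$. So for any abelian group $A$, the map
$$\mathrm{Map}(H\mathbb Z/2,\Sigma HA)\to\mathrm{Map}(Y,\Sigma HA)$$
is an inclusion of components. Thus $\mathcal N(R)$ is the set of splittings of the extension $\delta_2$. This is naturally the set of square roots of 2 in $K_1(R)$.

For an algebraic closure $\overline F$ we get $\mathcal N(\overline F)=\{\pm\sqrt2\}$. The map $\mathcal N(\overline F)\to\mathcal N'(\overline F)$ is a map of torsors under the homomorphism
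$$[Y,HK_1(\overline F)]\to[Y,M(\overline F)].$$
By Lemma 6.2 it is a bijection. It is also equivariant for $\mathrm{Aut}(\overline F/F)$. An element of $\mathcal N'(F)$ gives a fixed point of this action. So $\sqrt2$ is fixed, and $\sqrt2\in F$.

**(3)** The statement for $\mathbb Z$ is in Proposition 6.1. A splitting of the sheaf, evaluated at the field $\mathbb F_3$, would contradict the same proposition.

**(4)** The strict unit $[\Sigma^2\mathbb Z]$ is the composite $H\mathbb Z\to\mathrm{pic}(\mathbb Z)\to G(\mathbb Z)$, where the first map lifts multiplication by 2. Its image in $[H\mathbb Z,\overline G]$ equals the image of $\sigma$.

Since $[\Sigma H\mathbb Z,H\mathbb Z/2]=0$, sequence (7) shows that $[H\mathbb Z,SK_\otimes(\mathbb Z)]\to[H\mathbb Z,\overline G]$ is injective. So it suffices to show that $\sigma$ has infinite order. Its 2-completion corresponds to $w\in\{\pm1\}\times2^{\mathbb Z_2}$, and we proved that $w$ is 2 times a square. Such an element has infinite order. ∎
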